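\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cp}{\check\phi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

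\title[Universality at singular boundary points]{Universality for random normal matrices at singular boundary points with spectral singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the microscopic limit of a random normal matrix ensemble with point charges is determined by the charges and by the microscopic limits of the droplet and of the Laplacian of the potential, provided that the limiting droplet contains a half-strip of positive density. Neither symmetry nor analyticity is assumed. For a charge $c>-1$ at a regular boundary point or at a lemniscate crossing, we compute the limiting kernel from an integral operator whose determinant is a Painlev\'e IV tau function, and we show that this determinant has no real zeros. This extends the scaling limit of Byun, Lee and Yang to general potentials and to every real value of the critical parameter. The same theorem proves a conjecture of Ameur, Kang, Makarov and Wennman on cusps and double points.
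\end{abstract}

\maketitle

\section{Introduction and main results}\label{S_intro}

The eigenvalues of a random normal matrix of size $N$ with external potential $V$ form a planar Coulomb gas, with law proportional to
\begin{equation}\label{gas}
\prod_{j<k}|\lambda_j-\lambda_k|^2\prod_{j=1}^N e^{-NV(\lambda_j)}\,dA(\lambda_j),\qquad dA(\lambda):=d^2\lambda/\pi .
\end{equation}
For large $N$ they fill a compact set $S$, the \emph{droplet}. Their local statistics are known to be universal in the bulk \cite{AHM}, also after a point charge is inserted there \cite{AKS}. At regular boundary points, and without a charge, universality was proved by Hedenmalm and Wennman \cite{HW} and extended to droplets with several components by Cronvall and Wennman \cite{CW}. Both works assume a real analytic potential and a boundary made of smooth closed curves.

Less is known at singular boundary points. Near cusps and double points, Ameur, Kang, Makarov and Wennman \cite{AKMW} showed that non-trivial subsequential limits exist and conjectured their form. They also raised the problem of identifying the limit at the crossing point of a lemniscate. Byun, Lee and Yang \cite{BLY} addressed this problem for the potential $V(\zeta)=\frac1d|\zeta^d-a|^2$ with a charge $c$ at the origin, in the regime where $\cS=2\sqrt{N/d}\,(a-1)$ stays bounded. For $d=1$ and $c\in(-1,0)$ they expressed the limiting one-point function through the Painlev\'e IV Riemann--Hilbert problem of Bertola, Elias Rebelo and Grava \cite{BEG}. Other values of $c$ are reached by a recursion, and $d>1$ by the exact $d$-fold symmetry of $V$. Their formula requires the Riemann--Hilbert problem to be solvable. This is known for $\cS<-0.7701\ldots$, and a discrete set of exceptional values is expected in \cite{BLY}.

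In this paper we remove both the restriction on $\cS$ and the restriction to one potential. We first prove a universality theorem that treats regular points, crossings, cusps and double points together, with any finite number of charges. We then compute the limiting kernels.

\subsection{Setup}

We write $\Delta:=\pa\bp$ and $\jb{z}:=(1+|z|^2)^{1/2}$. Let $V_N:\C\to\R\cup\{+\infty\}$ be lower semicontinuous and finite on some open set, with $\liminf_{\zeta\to\infty}V_N(\zeta)/\log|\zeta|^2>1$. Its droplet $S_N$ is the support of its equilibrium measure \cite{ST}. Given centres $\zeta_N\in\C$ and scales $r_N\in\C\setminus\{0\}$, put
\[
\phi_N(z):=NV_N(\zeta_N+r_Nz),\qquad \Sigma_N:=(S_N-\zeta_N)/r_N .
\]
The charges are described by a fixed locally integrable function $\omega\ge0$ such that, for some $c\in\R$ and $R_0\ge1$,
\begin{equation}\label{omega}
\omega(z)\asymp|z|^{2c},\qquad |z|\ge R_0 .
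\end{equation}
The main example is $\omega=|z|^{2c}$ with $c>-1$, which inserts a charge $c$ at $\zeta_N$ in \eqref{gas}. Finite products $\prod_j|z-a_j|^{2c_j}$ with distinct $a_j$ and $c_j>-1$ are also allowed. The rescaled ensemble has law proportional to
\[
\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^N\omega(z_j)e^{-\phi_N(z_j)}\,dA(z_j),
\]
which we assume to have finite mass. It is determinantal, and its correlation kernel with respect to $\omega\,dA$ is
\[
K_N(z,w):=L_N(z,w)\,e^{-(\phi_N(z)+\phi_N(w))/2}.
\]
Here $L_N$ is the reproducing kernel of the polynomials of degree less than $N$ in $L^2(\omega e^{-\phi_N}dA)$. We write $K_N\to K$ if there are continuous unimodular functions $\theta_N$ such that $\theta_N(z)\overline{\theta_N(w)}K_N(z,w)\to K(z,w)$ locally uniformly on $\C^2$. All correlation functions then converge.

Our assumptions are as follows.
\begin{itemize}
\item[(A1)] There is $C_0>0$ such that, for large $N$, the function $\phi_N$ is $C^2$ on $\{\dist(z,\Sigma_N)<1\}$ and satisfies $\Delta\phi_N\le C_0\jb{z}^{C_0}$ there.
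\item[(A2)] There are $\phi\in C^2(\C)$ and a measurable set $\Sigma$ such that, on every disc, $\phi_N$ is $C^2$ for large $N$, $\Delta\phi_N\to\Delta\phi$ uniformly, and $\one_{\Sigma_N}\to\one_\Sigma$ in $L^1$.
\item[(A3)] Up to a null set, $\Sigma$ contains a half-strip on which $\inf\Delta\phi>0$.
\end{itemize}
A half-strip is the image of $(-\infty,0)\times(-\delta,\delta)$ under a rigid motion, for some $\delta>0$.

\subsection{Universality}

By Lemma~\ref{L_obstacle} below, there is a unique continuous function $u\ge0$ with
\begin{equation}\label{obstacle}
\Delta u=\one_{\C\setminus\Sigma}\,\Delta\phi,\qquad u=0\ \text{ a.e. on }\Sigma .
\end{equation}
Put $\cp:=\phi-u$. Let $\HH=\HH(\phi,\Sigma,\omega)$ be the space of entire functions $f$ such that
\begin{equation}\label{H}
\|f\|^2:=\int_\C|f|^2\omega e^{-\phi}\,dA<\infty
\quad\text{and}\quad |f|^2e^{-\cp}\ \text{has at most polynomial growth.}
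\end{equation}

\begin{thm}[\textbf{Universality}]\label{T_univ}
Assume \textup{(A1)--(A3)}. Then $\HH$ is a Hilbert space, its reproducing kernel $L$ is strictly positive on the diagonal, and
\[
K_N(z,w)\to L(z,w)\,e^{-(\phi(z)+\phi(w))/2}.
\]
In particular, the limiting point process depends only on $\Delta\phi$, $\Sigma$ and $\omega$.
\end{thm}

\begin{rmk}[The half-strip condition]\label{R_sharp}
We prove three facts about (A3) in Appendix~\ref{S_app}.
\begin{itemize}
\item[(a)] If $\Delta\phi\equiv1$, then (A3) holds if and only if $\Sigma$ has infinite area.
\item[(b)] If $\phi=|z|^{2d}$ and $\Sigma$ is a cone with vertex $0$, then (A3) holds if and only if $\Sigma$ has positive area.
\item[(c)] Under (A1) and (A2) alone, $K_N(0,0)$ need not converge, even if $\Delta\phi\equiv1$, $\omega\equiv1$ and $\Sigma$ is a disc.
\end{itemize}
\end{rmk}

As in \cite{CW}, we bound $L_N(z,z)$ from both sides by its extremal property. The upper bound adapts the normal families argument of \cite{AKM,CW}. For the lower bound, \cite{CW} builds trial kernels along a whole analytic boundary curve. We instead show that the rapidly decaying elements of $\HH$ are dense (Proposition~\ref{P_dense}). Such elements can be cut off and corrected by H\"ormander's estimate, as is customary in the bulk \cite{AHM}, and this step uses no regularity of the boundary.

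\subsection{Scaling limits}

For $c>-1$ and $s\in\R$, let $L^c_s$ be the reproducing kernel of
\[
\HH_s^c:=\HH\big(|z|^2,\{2\re z\le s\},|z|^{2c}\big).
\]
This space describes one charge near a straight edge. Let $D_\nu$ be the parabolic cylinder function, put $\kappa:=1/(\sqrt{2\pi}\,\Gamma(c))$, and define
\begin{equation}\label{PiJ}
\Pi_c(x,y):=\kappa\,\frac{D_c(x)D_{c-1}(y)-D_{c-1}(x)D_c(y)}{x-y},\qquad
J(x,z):=\frac1{(2\pi)^{1/4}}\sum_{k=0}^\infty\frac{D_{k+c}(x)\,z^k}{\Gamma(k+c+1)}.
\end{equation}
Set $F_c(s):=\det(1-\Pi_c)_{L^2(s,\infty)}$. When $F_c(s)\ne0$ and $f$ is smooth and rapidly decreasing at $+\infty$, we denote by $f_s$ the solution, square integrable on $(s,\infty)$, of
\begin{equation}\label{resolvent}
f_s(x)=f(x)+\int_s^\infty\Pi_c(x,y)f_s(y)\,dy,\qquad x\in\R .
\end{equation}
We then put
\[
q(s):=(D_c)_s(s),\qquad p(s):=(D_{c-1})_s(s),\qquad \Phi(s,z):=\big(J(\cdot,z)\big)_s(s).
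\]

\begin{thm}[\textbf{Point charge near an edge}]\label{T_PIV}
Let $c>-1$.
\begin{itemize}
\item[(i)] \textup{(\textbf{No exceptional values})} We have $F_c(s)>0$ for every $s\in\R$.
\item[(ii)] \textup{(\textbf{The kernel})} For all $s\in\R$ and $z,w\in\C$,
\begin{equation}\label{Lformula}
L_s^c(z,w)=\int_{-\infty}^s\Phi(t,z)\overline{\Phi(t,w)}\,dt
=\sum_{k=0}^\infty\frac{(z\bar w)^k}{\Gamma(k+c+1)}-\int_s^\infty\Phi(t,z)\overline{\Phi(t,w)}\,dt .
\end{equation}
At the charge, $L^c_s(0,0)=F_{c+1}(s)/(\Gamma(c+1)F_c(s))$.
\item[(iii)] \textup{(\textbf{Painlev\'e IV})} The function $\sigma:=F_c'/F_c$ is smooth on $\R$, and
\begin{equation}\label{sigmaPIV}
\sigma'=-\kappa pq,\qquad (\sigma'')^2+4(\sigma')^2(\sigma'+c)-(s\sigma'-\sigma)^2=0 .
\end{equation}
With $\Theta(s,z):=(2\pi)^{1/4}-\int_s^\infty q(t)\Phi(t,z)\,dt$, we have
\begin{equation}\label{Lax}
\pa_s\begin{pmatrix}\Phi\\ \Theta\end{pmatrix}
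=\begin{pmatrix}z-s/2&\kappa p\\ q&0\end{pmatrix}\begin{pmatrix}\Phi\\ \Theta\end{pmatrix}.
\end{equation}
\end{itemize}
\end{thm}

The Painlev\'e equation for $F_c$ is known. For a positive integer $c$, the function $F_c$ is the distribution of the largest eigenvalue of the $c\times c$ GUE, studied by Tracy and Widom \cite{TW}, and it appears in the edge moments of the Ginibre characteristic polynomial \cite{DS}. For real $c$, the determinant was related to Painlev\'e IV by Xia, Xu and Zhao \cite{XXZ}. We rederive \eqref{sigmaPIV} by the method of \cite{TW}, because the same computation gives \eqref{Lax}.

For an integer $d\ge1$, define
\begin{equation}\label{Kcd}
K_s^{c,d}(z,w):=d\,e^{-(|z|^{2d}+|w|^{2d})/2}\sum_{l=0}^{d-1}(z\bar w)^l\,L_s^{\frac{c+l+1}{d}-1}(z^d,w^d).
\end{equation}

\begin{thm}[\textbf{Lemniscate crossings and regular boundary points}]\label{T_lem}
Let $d\ge1$, $c>-1$ and $\omega=|z|^{2c}$.
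\begin{itemize}
\item[(i)] \textup{(\textbf{Arbitrary polynomial lemniscates})} Let $P$ be a polynomial of degree $m$ with $P(\zeta)=\zeta^d+O(\zeta^{d+1})$ at $0$. Let $V_N=\frac1m|P-a_N|^2$, where $a_N\in\R$ and $2\sqrt{N/m}\,(a_N-1)\to\cS\in\R$. With $\zeta_N=0$ and $r_N=e^{i\pi/d}(m/N)^{1/(2d)}$, we have $K_N\to K^{c,d}_{-\cS}$.
\item[(ii)] \textup{(\textbf{General potentials})} Let $V_N=V$ be $C^2$ near its droplet $S$, and let $0\in\pa S$. Suppose that, for some $\tau>0$,
\[
\Delta V(\zeta)=(\tau d^2+o(1))|\zeta|^{2d-2}\quad(\zeta\to0),\qquad
\one_{S/r}\to\one_{\{\re z^d\le0\}}\ \text{in }L^1_{\rm loc}\quad(r\downarrow0).
\]
With $\zeta_N=0$ and $r_N=(\tau N)^{-1/(2d)}$, we have $K_N\to K_0^{c,d}$. If $d=1$ and the charge is placed at $\zeta_N=-sr_N/2$ instead, then $K_N\to K_s^{c,1}$ for every $s\in\R$.
\end{itemize}
\end{thm}

The model of \cite{BLY} is the case $P=\zeta^d$ of (i), up to the rotation by $\pi/d$. For $d=1$ and $c=0$, part (ii) gives the soft edge universality of \cite{HW,CW} for $C^2$ potentials, at any boundary point with a tangent half-plane and with no condition on the rest of the boundary.

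\begin{cor}[\textbf{Cusps and double points}]\label{C_cusp}
Let $V_N=V$ be $C^2$ near $S$, and let $\omega\equiv1$. Suppose that $\zeta_N\to\zeta_*\in S$, that $N|r_N|^2\Delta V(\zeta_*)\to1$, and that $\one_{\Sigma_N}\to\one_{\{2\re z\in I\}}$ in $L^1_{\rm loc}$ for an interval $I$ of positive length. Then
\begin{equation}\label{KI}
K_N(z,w)\to e^{z\bar w-|z|^2/2-|w|^2/2}\,\frac1{\sqrt{2\pi}}\int_Ie^{-(z+\bar w-t)^2/2}\,dt .
\end{equation}
\end{cor}

In \cite{AKMW}, $V$ is real analytic, $\zeta_*$ is a cusp or a double point of $\pa S$, and $\zeta_N$ is a point of $S$ nearest to $\zeta_*$ among those at distance $T/\sqrt{N\Delta V(\zeta_*)}$ from $\pa S$. As noted there, the suitably rotated droplets $\Sigma_N$ tend to the strip $|\re z|\le T$. Hence \eqref{KI} holds with $I=[-2T,2T]$ for every $T>0$. This is the conjecture stated after Theorem~4 of \cite{AKMW}. The related problem of bulk universality for almost Hermitian ensembles was recently treated by Ameur \cite{Am}.

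\medskip
The proofs are arranged as follows.
\begin{itemize}
\item Section~\ref{S_est} contains the potential theory and the weighted estimates.
\item Section~\ref{S_limit} proves the density statement and Theorem~\ref{T_univ}.
\item Section~\ref{S_PIV} proves Theorem~\ref{T_PIV}, independently of the two preceding sections.
\item Section~\ref{S_apps} deduces Theorem~\ref{T_lem} and Corollary~\ref{C_cusp}, and Appendix~\ref{S_app} proves Remark~\ref{R_sharp}.
\end{itemize}

\section{Obstacle functions and weighted estimates}\label{S_est}

In Sections~\ref{S_est} and \ref{S_limit}, $N$ is large, constants do not depend on $N$, and $\mathbb D_R:=\{|z|<R\}$. We use two classical results.

First, since $V_N$ is $C^2$ near $S_N$, the rescaled equilibrium measure of mass $N$ is $\mu_N:=\one_{\Sigma_N}\Delta\phi_N\,dA$. For a suitable constant, the continuous function $\cp_N(z):=\int\log|z-w|^2d\mu_N(w)+\text{const}$ satisfies
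\begin{equation}\label{Frostman}
\cp_N=\phi_N\ \text{ on }\Sigma_N,\qquad \cp_N\le\phi_N\ \text{ a.e. on }\C .
\end{equation}
See \cite[Theorem I.1.3]{ST} and \cite{HM}.

The second is H\"ormander's estimate. Let $\psi$ be subharmonic on $\C$ with $\Delta\psi\ge b$ as distributions, where $b\ge0$ is continuous. Whenever the right-hand side below is finite, there is $v$ with
\begin{equation}\label{Horm}
\bp v=g,\qquad \int|v|^2e^{-\psi}\,dA\le\int\frac{|g|^2}{b}\,e^{-\psi}\,dA ,
\end{equation}
where $0/0:=0$. For $b>0$ this is \cite[Theorem 2.2.1$'$]{Ho}. The general case follows by adding $t|z|^2$ to $\psi$ and taking a weak limit as $t\downarrow0$.

\begin{lem}\label{L_obstacle}
Assume \textup{(A1)}, \textup{(A2)} and that $\Sigma$ has positive area. Then \eqref{obstacle} has a unique continuous solution $u$, and $u\ge0$. There are polynomials $H_N$ such that $\phi_N-2\re H_N\to\phi$ and $\cp_N-2\re H_N\to\cp$ locally uniformly.
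\end{lem}

\begin{proof}
The difference of two solutions is harmonic on $\C$ and vanishes on a set of positive area, so it is zero.

Take any $R$ so large that $\Sigma\cap\mathbb D_{R/2}$ has positive area. On $\mathbb D_R$, the function $u_N:=\phi_N-\cp_N$ is non-negative and vanishes on $\Sigma_N$. Its Laplacian $\one_{\C\setminus\Sigma_N}\Delta\phi_N$ is uniformly bounded and converges in $L^1(\mathbb D_R)$. Hence the logarithmic potentials $w_N$ of $\one_{\mathbb D_R}\Delta u_N\,dA$ converge uniformly on $\mathbb D_R$. The harmonic functions $u_N-w_N$ are uniformly bounded below, and they are uniformly bounded on the non-empty sets $\Sigma_N\cap\mathbb D_{R/2}$. By Harnack's inequality, $(u_N)$ is precompact for locally uniform convergence. Since $u_N\one_{\Sigma_N}=0$, every limit solves \eqref{obstacle}. By uniqueness, $u_N\to u\ge0$.

On $\mathbb D_R$, the difference $\phi_N-\phi$ is the potential of $\one_{\mathbb D_R}\Delta(\phi_N-\phi)\,dA$, which tends to $0$ uniformly, plus a harmonic function. The latter is a uniform limit on $\mathbb D_{R/2}$ of real parts of polynomials. A diagonal choice gives $H_N$ with $\phi_N-2\re H_N\to\phi$. Subtracting $u_N\to u$ gives the last claim.
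\end{proof}

From now on we assume (A1)--(A3) and subtract $2\re H_N$ from both $\phi_N$ and $\cp_N$. Accordingly, we replace the polynomials by
\[
\PP_N:=\{Qe^{-H_N}: Q\text{ is a polynomial},\ \deg Q<N\},\qquad \|f\|_N^2:=\int|f|^2\omega e^{-\phi_N}\,dA,
\]
and write $L_N$ for the reproducing kernel of $\PP_N$. This only multiplies $K_N(z,w)$ by $e^{-i\im H_N(z)+i\im H_N(w)}$. Now $\phi_N\to\phi$ and $\cp_N\to\cp$ locally uniformly. In particular $\cp$ is subharmonic, with $\Delta\cp=\one_\Sigma\Delta\phi$.

The singularities of $\omega$ play no role in the estimates. Indeed, if $v$ is holomorphic in $\mathbb D_{R_0+2}$, the maximum principle and the mean value inequality bound $\sup_{\mathbb D_{R_0}}|v|^2$ by the integral of $|v|^2$ over $\mathbb D_{R_0+2}\setminus\mathbb D_{R_0}$. By \eqref{omega}, every measurable $v$ on $\C$ that is holomorphic in $\mathbb D_{R_0+2}$ therefore satisfies
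\begin{equation}\label{equiv}
\|v\|_N^2\asymp\int|v|^2\jb{z}^{2c}e^{-\phi_N}dA,\qquad
\|v\|^2\asymp\|v\|_*^2:=\int|v|^2\jb{z}^{2c}e^{-\phi}dA .
\end{equation}

\begin{lem}\label{L_mass}
For each $M>0$ there are continuous functions $U_N$, harmonic off $\Sigma_N$, such that $\cp_N-U_N$ is subharmonic and $|U_N-M\log\jb{z}^2|\le C_M$ on $\C$. There is also $U$ obeying the same bound such that $\cp-U$ is subharmonic.
\end{lem}

\begin{proof}
By (A3), the measure $\mu:=\one_\Sigma\Delta\phi\,dA$ has infinite mass. Fix a disc $D$ with $\mu(D)>M$. Then $\mu_N(D)>M$ for large $N$. The measures $\nu_N:=M\mu_N|_D/\mu_N(D)\le\mu_N$ have mass $M$, uniformly bounded densities and supports in $\overline D$. Take $U_N(z):=\int\log|z-w|^2d\nu_N(w)$, and define $U$ from $\mu$ in the same way.
\end{proof}

\begin{lem}[\textbf{Growth bound}]\label{L_growth}
There are $C,M>0$ such that $L_N(z,z)\le C\jb{z}^{2M}e^{\cp_N(z)}$ on $\C$.
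\end{lem}

\begin{proof}
Let $f\in\PP_N$ with $\|f\|_N=1$, and let $z\in\Sigma_N$. By (A1), $\Delta\phi_N\le b:=C\jb{z}^{C_0}$ on the unit disc about $z$, where we may take $b\ge1$. On this disc, $|f(w)|^2e^{-\phi_N(w)+b|w-z|^2}$ has a subharmonic logarithm, so it is subharmonic. Averaging over $|w-z|<b^{-1/2}$ and using \eqref{equiv}, we get
\[
|f(z)|^2e^{-\phi_N(z)}\le eb\int_{|w-z|<1}|f|^2e^{-\phi_N}dA\le C\jb{z}^{2M},\qquad M:=C_0/2+|c|.
\]
Take $U_N$ from Lemma~\ref{L_mass} with this $M$. By \eqref{Frostman}, the upper semicontinuous function $\log|f|^2-\cp_N-U_N$ is bounded above on $\Sigma_N$, uniformly in $N$ and $f$. It is subharmonic off $\Sigma_N$, and it tends to $-\infty$ at infinity because of the degree restriction. By the maximum principle the same bound holds on $\C$. Now take the supremum over $f$.
\end{proof}

\section{Large-$N$ limit of the correlation kernel}\label{S_limit}

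Put $k:=|c|+2$, and let $\HH_0$ be the space of entire functions $f$ with
\[
\int|f|^2\jb{z}^{2k}e^{-\cp}\,dA<\infty .
\]
Since $\cp\le\phi$, these functions have $\|f\|<\infty$. We approximate $\HH$ by $\HH_0$, and then $\HH_0$ by $\PP_N$.

\subsection{Density of decaying functions}

We multiply $f\in\HH$ by a decaying function that is holomorphic outside the half-strip. The resulting $\bp$-error is supported where $\cp$ equals $\phi$ and is strictly subharmonic, so it is controlled by $\|f\|$ alone.

\begin{prop}[\textbf{Density}]\label{P_dense}
Every $f\in\HH$ is a limit in the norm $\|\cdot\|$ of elements of $\HH_0$.
\end{prop}

\begin{proof}
By \eqref{equiv} we may use the norm $\|\cdot\|_*$. A rigid motion changes $\jb{z}$ by a bounded factor. We may therefore assume that, for some $\delta\in(0,1)$,
\[
\cp=\phi\quad\text{and}\quad\Delta\cp\ge\delta\qquad\text{on }\ \Omega:=\{\re z<1,\ |\im z|<\delta\}.
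\]

\emph{The multiplier.} Choose a smooth $\eta:\C\to[0,1]$ with bounded gradient, equal to $1$ within distance $\delta/4$ of $(-\infty,0]$ and to $0$ beyond distance $\delta/2$. For $0<\ve\le1$ put
\[
m_\ve(z):=\eta(z)\,e^{\ve z}+(1-\eta(z))\,e^{-(\ve z)^{1/3}},
\]
with the principal branch of the root. This function is smooth, and $\bp m_\ve=(e^{\ve z}-e^{-(\ve z)^{1/3}})\bp\eta$ is supported in $\supp\eta\subset\Omega$. We have $\re(\ve z)^{1/3}\ge\frac12|\ve z|^{1/3}$, and $\re z\le2-|z|$ on $\supp\eta$. Hence, uniformly in $\ve$,
\begin{equation}\label{m}
|m_\ve(z)|+|\bp m_\ve(z)|\le Ce^{-|\ve z|^{1/3}/2}.
\end{equation}
Moreover, $m_\ve\to1$ and $\bp m_\ve\to0$ pointwise as $\ve\to0$.

\emph{The weight.} For $\ell\ge1$, let $\Omega_\ell:=(-\ell,0)\times(-\delta,\delta)\subset\Omega$ and
\[
W_\ell(z):=\frac{\pi}{2\delta\ell}\int_{\Omega_\ell}\log\frac{|z-w|^2}{\ell^2}\,dA(w),\qquad\text{so that}\quad\Delta W_\ell=\frac{\pi}{2\delta\ell}\one_{\Omega_\ell}.
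\]
The function $W_\ell(\ell z)$ is an average of the potentials of the uniform probability measures on the segments $[-1,0]+iy$, $|y|<\delta/\ell$. Therefore $|W_\ell(z)-\log\jb{z/\ell}^2|\le C$, uniformly in $z$ and $\ell$. Fix $\ell$ with $\pi|c|/(2\delta\ell)\le\delta/4$, and put
\[
\psi_\ve:=\cp-cW_\ell-(k-c)W_{1/\ve}.
\]
For small $\ve$ we then have, with constants independent of $\ve$,
\[
\Delta\psi_\ve\ge\tfrac\delta2\one_\Omega,\qquad e^{-\psi_\ve}\asymp\jb{z}^{2c}\jb{\ve z}^{2(k-c)}e^{-\cp}.
\]

\emph{The correction.} Apply \eqref{Horm} to $\psi_\ve$, with a continuous $b$ such that $0\le b\le\frac\delta2\one_\Omega$ and $b=\frac\delta2$ on $\supp\eta$. Since $\cp=\phi$ on $\Omega$, we obtain $v_\ve$ with $\bp v_\ve=f\,\bp m_\ve$ and
\begin{equation}\label{ve}
\int|v_\ve|^2\jb{z}^{2c}\jb{\ve z}^{2(k-c)}e^{-\cp}dA
\le C\int_\Omega|\bp m_\ve|^2\jb{\ve z}^{2(k-c)}\,|f|^2\jb{z}^{2c}e^{-\phi}dA .
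\end{equation}
By \eqref{m}, the factor $|\bp m_\ve|^2\jb{\ve z}^{2(k-c)}$ is uniformly bounded, and it tends to $0$ pointwise. So the right-hand side tends to $0$ by dominated convergence.

The function $f_\ve:=m_\ve f-v_\ve$ is entire. It lies in $\HH_0$ by \eqref{m}, \eqref{ve} and the growth condition in \eqref{H}. Since $k>c$ and $\cp\le\phi$, \eqref{ve} also gives $\|v_\ve\|_*\to0$. Thus $\|f_\ve-f\|_*\le\|(m_\ve-1)f\|_*+\|v_\ve\|_*\to0$.
\end{proof}

\subsection{Approximation by weighted polynomials}

\begin{prop}[\textbf{Lower bound}]\label{P_lower}
For $f\in\HH_0\setminus\{0\}$ and $z_0\in\C$, we have
\[
\liminf_{N\to\infty}L_N(z_0,z_0)\ge|f(z_0)|^2/\|f\|^2 .
\]
\end{prop}

\begin{proof}
Let $R>R_0+|z_0|+2$. Choose a smooth $\chi:\C\to[0,1]$ that equals $1$ on $\mathbb D_R$, is supported in $\mathbb D_{R+2}$, and has $|\bp\chi|\le1$. Take $U_N$ from Lemma~\ref{L_mass} with $M=|c|+1$. The weight $\psi:=\cp_N-U_N+\log\jb{z}^2$ satisfies $\Delta\psi\ge\jb{z}^{-4}$ and $e^{-\psi}\asymp\jb{z}^{2|c|}e^{-\cp_N}$. By \eqref{Horm} there is $v_N$ with $\bp v_N=f\,\bp\chi$ and
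\[
\int|v_N|^2\jb{z}^{2|c|}e^{-\cp_N}dA\le C\int_{R<|z|<R+2}|f|^2\jb{z}^{2k}e^{-\cp_N}dA,
\]
where $C$ does not depend on $R$. As $N\to\infty$, the right-hand side tends to a number $\ve_R^2$. Since $f\in\HH_0$, we have $\ve_R\to0$ as $R\to\infty$.

The function $f_N:=\chi f-v_N$ is entire and lies in $L^2(e^{-\cp_N}dA)$. This means that $f_Ne^{H_N}\in L^2(\jb{z}^{-2N}dA)$, so $f_N\in\PP_N$. Since $v_N$ is holomorphic in $\mathbb D_R$, we may use \eqref{equiv}, \eqref{Frostman} and the mean value inequality to get
\[
\limsup_{N\to\infty}\|v_N\|_N\le C\ve_R,\qquad\limsup_{N\to\infty}|v_N(z_0)|\le C(z_0)\,\ve_R .
\]
Also $\|\chi f\|_N\to\|\chi f\|\le\|f\|$. In the inequality $|f_N(z_0)|^2\le L_N(z_0,z_0)\|f_N\|_N^2$, let $N\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_univ}]
By \eqref{equiv}, the entire functions with $\|f\|<\infty$ form a reproducing kernel Hilbert space. Let $\HH_1$ be the closure of $\HH_0$ in it, and let $L$ be the kernel of $\HH_1$. Proposition~\ref{P_lower} and Lemma~\ref{L_growth} give
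\begin{equation}\label{liminf}
L(z,z)\le\liminf_{N\to\infty}L_N(z,z)\le C\jb{z}^{2M}e^{\cp(z)}.
\end{equation}
Hence $\HH_1\subset\HH$, and Proposition~\ref{P_dense} shows that $\HH_1=\HH$.

Fix $z_0$, and choose $f_N\in\PP_N$ with $\|f_N\|_N=1$ and $|f_N(z_0)|^2=L_N(z_0,z_0)$. By Lemma~\ref{L_growth} and Montel's theorem, some subsequence that realises $\limsup L_N(z_0,z_0)$ converges locally uniformly to an entire function $f$ with $|f|^2\le C\jb{z}^{2M}e^{\cp}$. By Fatou's lemma $\|f\|\le1$. Thus $f\in\HH$, and
\[
\limsup_{N\to\infty}L_N(z_0,z_0)=|f(z_0)|^2\le L(z_0,z_0).
\]
Together with \eqref{liminf}, this gives $L_N\to L$ on the diagonal. The kernels $L_N$ are holomorphic in $(z,\bar w)$, and they are locally uniformly bounded by the Cauchy--Schwarz inequality. A function holomorphic in $(z,\bar w)$ is determined by its values on the diagonal, so $L_N\to L$ locally uniformly on $\C^2$.

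It remains to see that $L(z_0,z_0)>0$. Take $U$ from Lemma~\ref{L_mass} with $M=k+2$, and a compactly supported smooth $\chi$ equal to $1$ near $z_0$. Solve $\bp v=\bp\chi$ by \eqref{Horm} with $\psi=\cp-U+\log\jb{z}^2+\log|z-z_0|^2$. The singularity of $\psi$ forces $v(z_0)=0$. So $\chi-v$ lies in $\HH_0$ and takes the value $1$ at $z_0$.
\end{proof}

\section{Point charge near an edge and Painlev\'e IV}\label{S_PIV}

Fix $c>-1$. Let $\FF_c$ be the space of entire functions in $L^2(|z|^{2c}e^{-|z|^2}dA)$. It has the orthonormal basis $e_k(z):=z^k/\sqrt{\Gamma(k+c+1)}$, $k\ge0$. We describe the orthogonal complement of $\HH^c_s$ in $\FF_c$. For $c=0$, this reduces to the description by the Bargmann transform and the Paley--Wiener theorem in \cite{HH,CW}.

We use the following formulas from \cite[Chapter 12]{NIST}:
\begin{gather}
D_\nu'+\tfrac x2D_\nu=\nu D_{\nu-1},\qquad D_\nu'-\tfrac x2D_\nu=-D_{\nu+1},\qquad D_\nu(x)\sim x^\nu e^{-x^2/4}\quad(x\to+\infty),\label{Drec}\\
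D_\nu(0)=\frac{2^{\nu/2}}{\sqrt\pi}\,\Gamma\Big(\frac{\nu+1}2\Big)\cos\frac{\pi\nu}2,\qquad
D_\nu'(0)=\frac{2^{(\nu+1)/2}}{\sqrt\pi}\,\Gamma\Big(\frac\nu2+1\Big)\sin\frac{\pi\nu}2\quad(\nu>-1),\label{Dzero}\\
\frac1{2\pi i}\int_{1+i\R}z^\nu e^{z^2/2-xz}\,dz=\frac{e^{-x^2/4}}{\sqrt{2\pi}}\,D_\nu(x).\label{Dint}
\end{gather}
For $\nu>-1$ put $h_\nu:=(\sqrt{2\pi}\,\Gamma(\nu+1))^{-1/2}D_\nu$. Then $J(x,z)=\sum_kh_{k+c}(x)e_k(z)$, and \eqref{Drec} gives
\begin{align}
\Pi_{\nu+1}(x,y)-\Pi_\nu(x,y)&=h_\nu(x)h_\nu(y),\label{tele}\\
\Pi_\nu(x,y)&=\frac{h_\nu(x)h_\nu'(y)-h_\nu'(x)h_\nu(y)}{x-y}-\frac12h_\nu(x)h_\nu(y).\label{Wron}
\end{align}
The kernel $\Pi_c$ is real, symmetric and entire, and all its derivatives decrease rapidly on $[s,\infty)^2$. It therefore defines a trace class operator on $L^2(s,\infty)$. After translation to $L^2(0,\infty)$, this operator depends smoothly on $s$.

\subsection{A Bargmann transform with a charge}

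Let $\varrho:=(\nu+\frac12)^{1/2}$. By \eqref{Drec}, $h_\nu''+\varrho^2h_\nu=\frac{x^2}4h_\nu$. Variation of constants, \eqref{Dzero} and Stirling's formula give, locally uniformly on $\R$ as $\nu\to\infty$,
\begin{equation}\label{WKB}
h_\nu(x)=\frac{\cos(\varrho x-\frac{\pi\nu}2)+O(\varrho^{-1})}{\sqrt{\pi\varrho}},\qquad
h_\nu'(x)=-\sqrt{\frac\varrho\pi}\,\Big(\sin(\varrho x-\tfrac{\pi\nu}2)+O(\varrho^{-1})\Big).
\end{equation}
So the series for $J$ converges locally uniformly and may be differentiated in $x$ term by term. By \eqref{Drec},
\begin{equation}\label{JODE}
(\pa_x+\tfrac x2)J(x,z)=zJ(x,z)+(2\pi)^{1/4}\kappa D_{c-1}(x).
\end{equation}
Integrating this equation shows that $J(\cdot,z)$ and its derivatives are $O(e^{-x^2/4+Cx})$ as $x\to+\infty$. We define
\[
\BB g(z):=\int J(x,z)g(x)\,dx .
\]

\begin{lem}\label{L_Gram}
For every $s\in\R$, the transform $\BB$ defines a bounded operator $\BB_s:L^2(s,\infty)\to\FF_c$, and $\BB_s^*\BB_s=1-\Pi_c$. This operator is invertible on $L^2(s,\infty)$.
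\end{lem}

\begin{proof}
Let $g\in C_c^\infty(\R)$. By \eqref{tele},
\[
\|\BB g\|^2=\sum_{k\ge0}|\langle g,h_{k+c}\rangle|^2=\lim_{n\to\infty}\langle\Pi_{c+n}g,g\rangle-\langle\Pi_cg,g\rangle .
\]
Consider $h_\nu(x)h_\nu'(y)-h_\nu'(x)h_\nu(y)-\pi^{-1}\sin\varrho(x-y)$ on a compact set. It vanishes for $x=y$. By \eqref{WKB} and the differential equation for $h_\nu$, it is $O(\varrho^{-1})$ and its $x$-derivative is $O(1)$. By \eqref{Wron}, it follows that
\[
\Pi_\nu(x,y)-\frac{\sin\varrho(x-y)}{\pi(x-y)}\to0\qquad(\nu\to\infty)
\]
boundedly and almost everywhere on compact sets. The sine kernel is the projection onto the frequencies in $[-\varrho,\varrho]$, so $\langle\Pi_{c+n}g,g\rangle\to\|g\|_{L^2}^2$. This proves the first assertion, by density. In particular, $1-\Pi_c\ge0$ on every right half-line.

Suppose that $(1-\Pi_c)g=0$ in $L^2(s,\infty)$, and extend $g$ by zero. The non-negative operator $1-\Pi_c$ on $L^2(s-1,\infty)$ has vanishing quadratic form at $g$. Hence $g=\Pi_cg$ on $(s-1,\infty)$. The function $\Pi_cg$ is entire and vanishes on $(s-1,s)$, so $g=0$. Invertibility follows from the Fredholm alternative.
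\end{proof}

\begin{lem}\label{L_PW}
The space $\HH_s^c$ is the orthogonal complement in $\FF_c$ of the range of $\BB_s$.
\end{lem}

\begin{proof}
Write $z=x+iy$. For $f\in\FF_c$ put $\tilde f(z):=z^ce^{z^2/2}f(z)$ on $\{x>0\}$. The solution of \eqref{obstacle} is $u=\frac12(2x-s)_+^2$, so
\[
|f|^2e^{-\cp}=e^{s^2/2}\,\big|f(z)e^{z^2/2-sz}\big|^2\qquad\text{for }2x\ge s .
\]
The function $u$ is bounded on every left half-plane, and $|f|^2e^{-|z|^2}$ has polynomial growth by the mean value inequality. Therefore $f\in\HH_s^c$ if and only if $\tilde f(z)e^{-sz}$ has polynomial growth in $\{x\ge1\}$.

We have $\int_{x>0}|\tilde f|^2e^{-2x^2}dA\le\|f\|^2$. By subharmonicity, $\int|\tilde f(x+iy)|^2dy\le C\|f\|^2$, locally uniformly in $x>0$. The Paley--Wiener theorem for strips gives a function $\gamma$ such that
\[
\tilde f(z)=\int_\R e^{tz}\gamma(t)\,dt,\qquad\|e^{tx}\gamma\|_{L^2(dt)}\le C_x\|f\|\qquad(x>0).
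\]
We claim that $f\in\HH^c_s$ if and only if $\gamma=0$ a.e.\ on $(s,\infty)$. If $\gamma$ vanishes there, then $|\tilde f(z)e^{-sz}|\le\int_{-\infty}^se^{t-s}|\gamma|\,dt<\infty$ for $x\ge1$. Conversely, let $f\in\HH_s^c$ and $g\in C_c^\infty(s,\infty)$. By Parseval's formula,
\[
\int\gamma g\,dt=\frac1{2\pi}\int_\R\tilde f(x+iy)\Big(\int e^{-t(x+iy)}g(t)\,dt\Big)dy\qquad(x\ge1).
\]
The inner integral is $O(|z|^{-j}e^{-sx})$ for every $j$. Letting $x\to\infty$ gives $\int\gamma g\,dt=0$, and the claim follows.

Finally, for $g\in C_c^\infty(\R)$ we have
\[
\langle f,\BB g\rangle=(2\pi)^{1/4}\int\gamma(t)\,e^{t^2/4}\,\overline{g(t)}\,dt .
\]
For $f=z^k$ both sides equal $(2\pi)^{-1/4}\int D_{k+c}\,\bar g\,dt$, by \eqref{PiJ} and \eqref{Dint}. The general case follows because both sides are continuous in $f$. Hence $\gamma=0$ on $(s,\infty)$ if and only if $f$ is orthogonal to the range of $\BB_s$.
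\end{proof}

\begin{eg}[No charge]\label{E_zero}
For $c=0$ we have $\Pi_0=0$ and $\Phi(t,z)=J(t,z)=(2\pi)^{-1/4}e^{tz-z^2/2-t^2/4}$. The $h_k$ are the Hermite functions, so $\BB:L^2(\R)\to\FF_0$ is unitary, and $\HH^0_s=\BB L^2(-\infty,s)$. For any interval $I$, the reproducing kernel of $\BB L^2(I)$ is
\[
\int_IJ(t,z)\overline{J(t,w)}\,dt=\frac{e^{z\bar w}}{\sqrt{2\pi}}\int_Ie^{-(z+\bar w-t)^2/2}\,dt .
\]
\end{eg}

\subsection{Differential identities}

By Lemma~\ref{L_Gram}, equation \eqref{resolvent} is solvable for every $s$, and $f_s(x)$ is smooth in $(x,s)$. Write $A:=D_c$ and $B:=D_{c-1}$, and introduce the symmetric bilinear form $[f,g]:=\int_s^\infty f_s\,g\,dx$. The next lemma follows \cite{TW}.

\begin{lem}\label{L_TW}
If $f$, $g$ and their derivatives decrease rapidly at $+\infty$, then
\begin{align}
\tfrac d{ds}[f,g]&=-f_s(s)g_s(s),\label{TW0}\\
(\tfrac d{ds}+\tfrac s2)\big(f_s(s)\big)&=(f'+\tfrac x2f)_s(s)-\kappa\,p\,[A,f],\label{TW1}\\
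(\tfrac d{ds}-\tfrac s2)\big(f_s(s)\big)&=(f'-\tfrac x2f)_s(s)-\kappa\,q\,[B,f].\label{TW2}
\end{align}
\end{lem}

\begin{proof}
Differentiating \eqref{resolvent} in $s$ gives $\pa_sf_s=-f_s(s)\,(\Pi_c(\cdot,s))_s$. Hence $\frac d{ds}[f,g]=-f_s(s)\big(g(s)+[g,\Pi_c(\cdot,s)]\big)$, which is \eqref{TW0}.

By \eqref{Drec} we have $A'+\frac x2A=cB$ and $B'-\frac x2B=-A$. It follows that
\begin{equation}\label{comm}
\big(\pa_x+\pa_y+\tfrac{x-y}2\big)\Pi_c=-\kappa B(x)A(y),\qquad\big(\pa_x+\pa_y-\tfrac{x-y}2\big)\Pi_c=-\kappa A(x)B(y).
\end{equation}
Put $G_\pm:=(\pa_x+\pa_s\pm\frac x2)f_s(x)$. Apply $\pa_x+\pa_s\pm\frac x2$ to \eqref{resolvent} and integrate by parts in $y$. The boundary terms cancel, and we get
\[
G_\pm(x)=f'(x)\pm\tfrac x2f(x)+\int_s^\infty\Big(\big(\pa_x+\pa_y\pm\tfrac{x-y}2\big)\Pi_c\Big)(x,y)f_s(y)\,dy+\int_s^\infty\Pi_c(x,y)G_\pm(y)\,dy .
\]
Insert \eqref{comm}, solve for $G_\pm$, and set $x=s$. This gives \eqref{TW1} and \eqref{TW2}.
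\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_PIV}]
(i) By Lemma~\ref{L_Gram}, the operator $1-\Pi_c$ is positive and invertible on $L^2(s,\infty)$, so its determinant is positive.

(ii) By Lemmas~\ref{L_Gram} and \ref{L_PW}, the orthogonal projection of $\FF_c$ onto $\HH_s^c$ is $1-\BB_s(1-\Pi_c)^{-1}\BB_s^*$. In terms of kernels,
\begin{equation}\label{Lres}
L_s^c(z,w)=\sum_{k\ge0}e_k(z)\overline{e_k(w)}-\big[J(\cdot,z),\overline{J(\cdot,w)}\big].
\end{equation}
By \eqref{TW0}, $\pa_sL_s^c(z,w)=\Phi(s,z)\overline{\Phi(s,w)}$. The bracket in \eqref{Lres} tends to $0$ as $s\to+\infty$. As $s\to-\infty$, the spaces $\HH_s^c$ decrease to $\{0\}$ by the claim in the proof of Lemma~\ref{L_PW}, so $L^c_s\to0$. This proves \eqref{Lformula}. Since $J(\cdot,0)=h_c/\sqrt{\Gamma(c+1)}$, \eqref{Lres} also gives $\Gamma(c+1)L_s^c(0,0)=1-[h_c,h_c]$. By \eqref{tele} and the determinant formula for a rank one perturbation, this equals $F_{c+1}(s)/F_c(s)$.

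(iii) By \eqref{TW0}, $\Theta=(2\pi)^{1/4}-[A,J(\cdot,z)]$. So \eqref{Lax} follows from \eqref{TW1} and \eqref{JODE}. Put $\alpha:=c-\kappa[A,A]$ and $\beta:=1+\kappa[B,B]$. Lemma~\ref{L_TW} gives
\begin{equation}\label{system}
q'=-\tfrac s2q+\alpha p,\qquad p'=\tfrac s2p-\beta q,\qquad\alpha'=\kappa q^2,\qquad\beta'=-\kappa p^2 .
\end{equation}
Differentiating the determinant of the translated kernel $\Pi_c(x+s,y+s)$ and using \eqref{comm}, we find
\[
\sigma=-\operatorname{tr}\big((1-\Pi_c)^{-1}(\pa_x+\pa_y)\Pi_c\big)=\kappa[A,B].
\]
Thus $\sigma'=-\kappa pq$ and $\sigma''=-\kappa(\alpha p^2-\beta q^2)$. Moreover,
\[
\alpha\beta=c+\sigma',\qquad\sigma-s\sigma'=\kappa(\alpha p^2+\beta q^2).
\]
In each identity the two sides have the same derivative by \eqref{system}, and the same limit as $s\to+\infty$. Consequently $(\sigma-s\sigma')^2-(\sigma'')^2=4\alpha\beta(\kappa pq)^2=4(c+\sigma')(\sigma')^2$, which is \eqref{sigmaPIV}.
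\end{proof}

\begin{rmk}
Regard $U:=e^{-s^2/4}q$, $Z:=-\kappa pq$ and $Y:=-\alpha p/q$ as functions of $\cS=-s$. Then \eqref{system} gives
\[
U'=U(Y-\cS),\qquad Z'=ZY-\frac{Z^2+cZ}{Y},\qquad Y'=\cS Y-Y^2-2Z-c,
\]
which is the Painlev\'e IV system in \cite{BLY}. Our proof does not use the Riemann--Hilbert problem of \cite{BEG,BLY}, and we make no claim about its solvability.
\end{rmk}

\section{Multi-fold transformation and singular boundary points}\label{S_apps}

The following lemma is the multi-fold transformation of \cite{BLY}. We apply it to the limiting space, so the ensembles themselves need no symmetry.

\begin{lem}\label{L_fold}
For $\phi=|z|^{2d}$, $\Sigma=\{2\re z^d\le s\}$ and $\omega=|z|^{2c}$ with $c>-1$, condition \textup{(A3)} holds and the limiting kernel in Theorem~\ref{T_univ} is $K_s^{c,d}$.
\end{lem}

\begin{proof}
Far from the origin, $\Sigma$ contains a half-strip along the ray $\arg z=\pi/d$, so (A3) holds. The solution of \eqref{obstacle} is $u=\frac12(2\re z^d-s)_+^2$. Hence $\HH$ is invariant under rotation by $2\pi/d$. It is therefore the orthogonal sum, over $0\le l<d$, of its subspaces of functions $z^lg(z^d)$ with $g$ entire. With $c_l:=\frac{c+l+1}d-1>-1$, the substitution $w=z^d$ gives
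\[
\|z^lg(z^d)\|^2=\frac1d\int|g(w)|^2|w|^{2c_l}e^{-|w|^2}dA(w).
\]
The growth conditions also correspond, so $z^lg(z^d)\in\HH$ if and only if $g\in\HH_s^{c_l}$. Adding the $d$ reproducing kernels gives \eqref{Kcd}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_lem}]
By Theorem~\ref{T_univ} and Lemma~\ref{L_fold}, it suffices to check (A1) and (A2).

(i) Let $\check Q(w)$ equal $|w|^2$ for $|w|\le1$ and $1+\log|w|^2$ otherwise. The function $\frac1m\check Q(P-a_N)$ is subharmonic, is at most $V_N$, and is $\log|\zeta|^2+O(1)$ at infinity. It equals $V_N$ on the support of its Laplacian. By \cite[Theorem I.3.3]{ST}, this support is the droplet, so $S_N=\{|P-a_N|\le1\}$. Next,
\[
\Delta\phi_N(z)=|r_N|^{2-2d}|P'(r_Nz)|^2
\]
is at most $C\jb{z}^{2m-2}$ and tends to $d^2|z|^{2d-2}=\Delta|z|^{2d}$ locally uniformly. With $\ve:=\sqrt{m/N}$ we have $r_N^d=-\ve$. Therefore, locally uniformly,
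\[
|P(r_Nz)-a_N|^2=1+\ve\,\big(2\re z^d+\cS+o(1)\big).
\]
Hence $\one_{\Sigma_N}\to\one_{\{2\re z^d\le-\cS\}}$ almost everywhere.

(ii) On a compact neighbourhood of $S$ we have $\Delta V\le C|\zeta|^{2d-2}$. Since $\Delta\phi_N(z)=Nr_N^2\,\Delta V(\zeta_N+r_Nz)$ and $\tau Nr_N^{2d}=1$, this gives (A1). The two hypotheses give (A2) with $\phi=|z|^{2d}$ and $\Sigma=\{\re z^d\le0\}$. For $d=1$, moving the centre to $-sr_N/2$ turns $\Sigma$ into $\{2\re z\le s\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C_cusp}]
Since $\Delta V$ is continuous near $S$, conditions (A1)--(A3) hold with $\phi=|z|^2$. The solution of \eqref{obstacle} is $u=\frac12\dist(2\re z,I)^2$. Thus $f\in\FF_0$ belongs to $\HH$ if and only if $f\in\HH^0_{\sup I}$ and $f(-\,\cdot)\in\HH^0_{-\inf I}$, where the condition at an infinite endpoint is void. Since $J(-t,-z)=J(t,z)$ for $c=0$, Example~\ref{E_zero} shows that $\HH=\BB L^2(I)$. Theorem~\ref{T_univ} now gives \eqref{KI}.
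\end{proof}

\appendix

\section{The half-strip condition}\label{S_app}

We prove the statements of Remark~\ref{R_sharp}. In (a) and (b) the area condition is clearly necessary, so suppose that it holds. Then $u$ exists by Lemma~\ref{L_obstacle}, and $u\in C^1\cap W^{2,2}_{\rm loc}$. Hence $\Delta u=0$ a.e.\ on $\{u=0\}$. Since $\Delta\phi>0$ a.e., the sets $\Sigma$ and $\{u=0\}$ agree up to a null set.

(a) The function $u\ge0$ solves $\Delta u=\one_{\{u>0\}}$ on all of $\C$. Such solutions are convex \cite{Ca}. So $\{u=0\}$ is a closed convex set of infinite area. It contains a disc and a ray, and hence a half-strip.

(b) By uniqueness, $u=|z|^{2d}g(\arg z)$. On each maximal arc $(\vartheta_0,\vartheta_1)$ where $g>0$, we have $g''+4d^2g=4d^2$ and $g(\vartheta_0)=g'(\vartheta_0)=0$. Thus $g(\vartheta)=1-\cos2d(\vartheta-\vartheta_0)$, and the arc has length $\pi/d$. So $\{u=0\}$ is the complement of finitely many sectors. Having positive area, it contains a sector.

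(c) Take $\omega\equiv1$ and $V_N(\zeta)=\phi_N(\sqrt N\zeta)/N$, where
\[
\phi_N:=\min\Big\{|z|^2,\ \Lambda(z)+|z|^2-N-N\log\frac{|z|^2}N\Big\},\qquad\Lambda(z):=\frac34+\frac34\log\frac{4|z|^2}3 .
\]
The first term is the smaller one inside a circle on which $|z|^2\sim N/e$, and the second is the smaller one outside it. Let
\[
\Sigma_N:=\{|z|^2\le\tfrac34\}\cup\{N\le|z|^2\le2N-\tfrac34\}.
\]
The measure $\one_{\Sigma_N}dA$ has mass $N$. Its potential, normalised to vanish at $0$, equals $\phi_N$ on $\Sigma_N$, equals $\Lambda$ between the two components, and is at most $\phi_N$ everywhere. So $\Sigma_N$ is the rescaled droplet, and (A1) and (A2) hold with $\phi=|z|^2$ and $\Sigma=\{|z|^2\le\frac34\}$.

By radial symmetry, $K_N(0,0)=1/\int e^{-\phi_N}dA$. The second term in the minimum is at least $\Lambda(z)+(|z|-\sqrt N)^2$. Therefore $\int e^{-\phi_N}dA=1+O(N^{-1/4})$, and $K_N(0,0)\to1$.

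Now, for odd $N$ only, lower $\phi_N$ to $\Lambda+1$ on the closed annulus $\sqrt N/3\le|z|\le\sqrt N/2$. This affects neither the droplet nor (A1) and (A2), but it makes $\int e^{-\phi_N}dA$ at least a constant multiple of $N^{1/4}$. Then $K_N(0,0)$ tends to $0$ along odd $N$ and to $1$ along even $N$.

\end{document}
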